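\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Lines}{\mathcal{L}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}

\title[Volume growth and parallel lines]{Volume growth and parallel lines in manifolds without conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A complete simply connected manifold without conjugate points can resemble Euclidean space through the growth of its balls or through the behavior of its parallels. We relate the two by integrating, over the space of lines, the sum of the two Busemann functions of a line. This gives a monotonicity formula for the volume of balls that involves no curvature. We deduce that, in every dimension, the asymptotic volume ratio exists, is at least $1$, and equals $1$ only for Euclidean space. The inequality and its equality case were known for surfaces and for covers of compact manifolds. We then show that a plane without conjugate points is flat as soon as a single line satisfies the parallel postulate. This answers a question of Burns--Knieper on Euclid's fifth postulate and proves their conjecture on foliations by geodesics at bounded distance.
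\end{abstract}

\maketitle

\section{Introduction}

A complete Riemannian manifold has no conjugate points when the geodesics of its universal cover never stop minimizing. The condition is weaker than nonpositive curvature, as Gulliver showed \cite{Gulliver}, and gives no pointwise comparison with Euclidean space. It is nevertheless behind many rigidity theorems. Hopf \cite{Hopf} and Burago--Ivanov \cite{BI94} proved that tori without conjugate points are flat. Green--Gulliver \cite{GreenGulliver} and Croke \cite{Croke91} proved the same for metrics on $\R^n$ that are Euclidean outside a compact set. These theorems rely on a compact quotient or on a given model at infinity. In this paper we assume neither.

We call a smooth, complete, simply connected Riemannian manifold without conjugate points a \emph{straight manifold}, as it is a straight space in the sense of Busemann \cite{Busemann}. Azemar \cite{Azemar} compares the horofunction and visual compactifications of such spaces. Each horofunction decreases with unit speed along exactly one geodesic $\gamma$ through the basepoint, and the monotonicity of $t\mapsto d(x,\gamma(t))-t$ places it below the Busemann function $B_\gamma$. The same monotonicity, applied to the reversed geodesic $\bar\gamma$, places it above $-B_{\bar\gamma}$. Hence the nonnegative function
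\[
B_\gamma+B_{\bar\gamma},
\]
which we call the \emph{gap} of $\gamma$, bounds the size of the fiber of the horoboundary over $\gamma$. In Euclidean space all gaps vanish. We integrate the gaps over the lines that meet a ball, and find that they are controlled by the growth of volume.

\subsection{Volume growth of straight manifolds}
Denote by $D(o,r)$ the open ball of radius $r$ around $o$, and by $\omega_n$ the volume of the Euclidean unit ball. In a straight manifold of dimension $n$, the ratio $\vol D(o,r)/\omega_nr^n$ is bounded below by a positive constant smaller than $1$ that depends only on $n$, as shown by Croke \cite{Croke80}. The ratio itself can be smaller than $1$, since the curvature may be positive near $o$. It is then natural to look at large radii.

\begin{question}\label{qu:volume}
Does every straight manifold satisfy $\liminf_{r\to\infty}\vol D(o,r)/\omega_nr^n\ge1$, with equality only if it is flat?
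\end{question}

Croke \cite{Croke92} gave a positive answer for universal covers of compact manifolds, and Burago--Ivanov \cite{BI95} proved the corresponding statement for arbitrary $\mathbb Z^n$-periodic metrics on $\R^n$. Bangert--Emmerich \cite{BE} answered the question for all surfaces, by combining Hopf's method with the Gauss--Bonnet theorem. To our knowledge it has remained open in every dimension $n\ge3$. We answer it in the following stronger form.

\begin{theorem}\label{th:volume}
Let $M$ be a straight manifold of dimension $n\ge2$. Then the limit
\[
\theta(M)=\lim_{r\to\infty}\frac{\vol D(o,r)}{\omega_nr^n}
\]
exists in $[1,\infty]$ and does not depend on $o$. It is equal to $1$ if and only if $M$ is isometric to Euclidean space. Furthermore, every ball of radius $r$ in $M$ has volume at most $\theta(M)\,\omega_nr^n$.
\end{theorem}

Smoothed cones of nonpositive curvature and hyperbolic space show that every value in $[1,\infty]$ occurs. The volume ratio $f(r)=\vol D(o,r)/\omega_nr^n$ need not be monotone. We show instead that, when $f$ is bounded, its average
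\[
\frac2\pi\int_0^{\pi/2}f\Big(\frac{r}{\sin\alpha}\Big)\,d\alpha
\]
is nondecreasing in $r$ (see Proposition \ref{pr:limit}).

Guillarmou--Mazzucchelli--Tzou \cite{GMT} extended Croke's theorem on compactly supported perturbations to metrics that approach the Euclidean one at a polynomial rate, together with their derivatives. Theorem \ref{th:volume} removes both the rate and the derivatives.

\begin{corollary}\label{co:asymptotic}
A smooth Riemannian metric $g$ on $\R^n$ without conjugate points such that $g_{ij}(x)\to\delta_{ij}$ as $|x|\to\infty$ is flat.
\end{corollary}

\subsection{Parallel lines in Riemannian planes}
By a \emph{Riemannian plane} we mean $\R^2$ with a smooth complete Riemannian metric. A complete geodesic satisfies the \emph{parallel postulate} if through every point outside of it there passes exactly one complete geodesic disjoint from it. The following two problems go back to Burns--Knieper \cite{BK}; see also the list by Burns--Matveev \cite{BM}.

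\begin{question}[Burns--Knieper]\label{qu:parallel}
If every geodesic of a Riemannian plane satisfies the parallel postulate, must the plane be flat?
\end{question}

\begin{conjecture}[Burns--Knieper]\label{cj:foliation}
A Riemannian plane without conjugate points that is foliated by geodesics, any two of them at finite Hausdorff distance, is flat.
\end{conjecture}

Ge--Guijarro--Sol\'orzano \cite{GGS} obtained flatness from the parallel postulate for planes that admit a total curvature. Ge--Guijarro \cite{GG} proved Conjecture \ref{cj:foliation} under that same assumption, and also under a visibility assumption. We need no additional hypothesis, and we find that one line is enough. In the next statement, ``almost every'' refers to the Liouville measure on the set of lines.

\begin{theorem}\label{th:oneline}
Let $M$ be a Riemannian plane without conjugate points. Then the following five statements are equivalent:
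\begin{enumerate}
\item The plane $M$ is flat.
\item Some line satisfies the parallel postulate.
\item Some line is met by almost every line.
\item Some geodesic $\gamma$ satisfies $B_\gamma=-B_{\bar\gamma}$.
\item The horoboundary of $M$ is invariant under $\xi\mapsto-\xi$.
\end{enumerate}
\end{theorem}

The statement is specific to Riemannian metrics, since a normed plane with a smooth, strictly convex norm satisfies the last four conditions. Both problems follow from it.

\begin{corollary}\label{co:parallel}
A Riemannian plane in which every geodesic satisfies the parallel postulate is isometric to the Euclidean plane.
\end{corollary}

\begin{corollary}\label{co:foliation}
Conjecture \ref{cj:foliation} holds.
\end{corollary}

\subsection{Outline of the paper and a note for the reader interested in volume growth}
In Section \ref{se:definitions} we recall what we need about horofunctions and the space of lines. In Section \ref{se:volume} we prove the monotonicity formula and Theorem \ref{th:volume}. Section \ref{se:background} collects the integral geometry of straight planes. In Section \ref{se:oneline} we prove Theorem \ref{th:oneline}, and in Section \ref{se:BK} we deduce its two corollaries.

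The reader interested only in volume growth can stop after Section \ref{se:volume}. The tools there are classical: the formulas of Santal\'o and Crofton, whose use for volume estimates we take from the work of Croke, and Abel's inversion formula. None of the rigidity theorems quoted above is used in the proofs.

\section{Metric and measure definitions}\label{se:definitions}

Throughout the paper $M$ is a straight manifold of dimension $n\ge2$ with a basepoint $o$, and $\rho=d(o,\cdot)$. Every exponential map of $M$ is a diffeomorphism. Hence every unit speed geodesic $\gamma\colon\R\to M$ is an isometric embedding, and we call its image a \emph{line}. Two distinct lines meet at most once. We denote by $u^+$ and $u^-$ the positive and negative parts of a function $u$.

\subsection{Horofunctions and gaps}
Let $\gamma$ be a geodesic with image $\ell$, and let $\bar\gamma(t)=\gamma(-t)$. By the triangle inequality, $d(x,\gamma(t))-t$ is nonincreasing in $t$. Its limit is the \emph{Busemann function} $B_\gamma(x)$. The \emph{gap} $\beta_\ell=B_\gamma+B_{\bar\gamma}$ does not depend on the parametrization of $\ell$, and
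\begin{equation}\label{eq:gap}
d(x,\gamma(T))+d(x,\gamma(-T))-2T\ \searrow\ \beta_\ell(x)\ge0\qquad\text{as }T\to\infty.
\end{equation}
We write $\beta(\ell)$ for $\beta_\ell(o)$.

The \emph{horoboundary} is the set of locally uniform limits of the functions $d(x,\cdot)-d(x,o)$ as $x$ leaves every compact set. A geodesic $\gamma$ with $\gamma(0)=o$ is \emph{optimal} for a horofunction $\xi$ if $\xi(\gamma(t))=-t$ for all $t\in\R$. As $\xi$ is $1$-Lipschitz, this implies $-B_{\bar\gamma}\le\xi\le B_\gamma$. We shall use the following result for the last condition of Theorem \ref{th:oneline}.

\begin{proposition}[Azemar {\cite[Propositions 1.4 and 3.4]{Azemar}}]\label{pr:azemar}
Every horofunction has exactly one optimal geodesic starting at $o$. If the map $\gamma\mapsto B_\gamma$, defined on the geodesics starting at $o$, is continuous at $\gamma$, then $B_\gamma$ is the only horofunction for which $\gamma$ is optimal.
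\end{proposition}

\subsection{The space of lines}
Let $PM$ be the bundle of unit tangent vectors up to sign. Its fibers $P_x$ carry the round measure, of total mass $n\omega_n/2$, and together with the volume of $M$ these define the Liouville measure $\lambda$. Since the geodesic flow preserves the Liouville measure, there is a locally finite measure $\mu$ on the set $\Lines$ of unoriented lines with the following two properties \cite[Chapter 19]{Santalo}. For every measurable $\varphi\ge0$ on $PM$ we have Santal\'o's formula
\begin{equation}\label{eq:santalo}
\int_{PM}\varphi\,d\lambda=\int_\Lines\int_\ell\varphi\,ds\,d\mu(\ell),
\end{equation}
and for every smooth hypersurface $\Sigma$ with unit normal $\nu$ we have Crofton's formula
\begin{equation}\label{eq:crofton}
\int_\Lines\sum_{x\in\ell\cap\Sigma}\varphi(T_x\ell)\,d\mu(\ell)=\int_\Sigma\int_{P_x}\varphi(v)\,|\langle v,\nu\rangle|\,dv\,dx.
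\end{equation}
For $\varphi=1$ the right hand side of \eqref{eq:crofton} is $\omega_{n-1}\area(\Sigma)$.

Denote $D_r=D(o,r)$, $V(r)=\vol D_r$ and $f(r)=V(r)/\omega_nr^n$. The function $f$ is smooth on $[0,\infty)$, with $f(0)=1$. Since $V$ is increasing,
\begin{equation}\label{eq:slow}
f(t_1)\le(t_2/t_1)^nf(t_2)\qquad\text{for }0<t_1\le t_2.
\end{equation}
Let $E_r$ be the set of lines that meet $D_r$. Each of them crosses $\partial D_r$ at least twice, so
\begin{equation}\label{eq:mubound}
\mu(E_r)\le\tfrac12\,\omega_{n-1}V'(r).
\end{equation}

For a direction $v$ at a point other than $o$, let $|\dot\rho|=|\langle v,\nabla\rho\rangle|$, and define
\[
p(v)=d(o,\text{the line tangent to }v),\qquad q(v)=\rho\sqrt{1-\dot\rho^2}.
\]
Both functions are continuous and at most $\rho$. The first is constant along lines, and the second is the value that $p$ would have in Euclidean space.

\section{Volume growth of straight manifolds}\label{se:volume}

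\subsection{Integrating the gap}
We begin by rewriting \eqref{eq:gap} as an inequality between integrals along a line.

\begin{lemma}\label{le:line}
Let $F\colon[0,\infty)\to[0,\infty)$ be nondecreasing and locally absolutely continuous, with $F=0$ on $[0,r]$ and $F(t)=t-c$ for large $t$. Let $w=F'(\rho)\,|\dot\rho|-1$. Then every $\ell\in E_r$ satisfies
\[
\int_\ell w^-\,ds+\beta(\ell)\le\int_\ell w^+\,ds+2c.
\]
\end{lemma}

\begin{proof}
Parametrize $\ell$ by a geodesic $\gamma$ with $\gamma(0)\in D_r$. On each of $[-T,0]$ and $[0,T]$ the function $\rho\circ\gamma$ takes every value between $r$ and its value at the outer endpoint. Hence, for large $T$,
\[
\int_{-T}^TF'(\rho)\,|\dot\rho|\,ds\ge F(\rho(\gamma(T)))+F(\rho(\gamma(-T)))\ge2T+\beta(\ell)-2c,
\]
where the last step is \eqref{eq:gap}. Since $w^-\le1$, this gives
\[
\int_{-T}^Tw^-\,ds+\beta(\ell)\le\int_{-T}^Tw^+\,ds+2c,
\]
and we let $T\to\infty$.
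\end{proof}

We shall take $F(t)=\sqrt{t^2-r^2}$, which is arc length along a Euclidean line tangent to the sphere of radius $r$. The corresponding function $w$ on $\{\rho>r\}$ is
\begin{equation}\label{eq:w}
w_r=\frac{\rho\,|\dot\rho|}{\sqrt{\rho^2-r^2}}-1=\sqrt{\frac{\rho^2-q^2}{\rho^2-r^2}}-1,
\end{equation}
and it has the sign of $r-q$. Let $\Delta_r\subset\{\rho>r\}$ be the set of directions for which exactly one of $p<r$ and $q<r$ holds. For $R>r$ we define the \emph{defect}
\[
S_R(r)=\int_{\Delta_r\cap\{\rho<R\}}|w_r|\,d\lambda+\int_{E_r}\beta\,d\mu,
\qquad S(r)=\lim_{R\to\infty}S_R(r).
\]
It is nonnegative, and it vanishes in Euclidean space.

\begin{proposition}\label{pr:main}
For all $0<r<R$ we have
\[
\frac{S_R(r)}{\omega_{n-1}\omega_n\,r^{n+1}}\le\int_r^R\frac{f'(t)\,dt}{\sqrt{t^2-r^2}}+\frac{rf'(r)+nf(r)}{R}.
\]
\end{proposition}

\begin{proof}
Apply Lemma \ref{le:line} to the function $F$ that vanishes on $[0,r]$, equals $\sqrt{t^2-r^2}$ on $[r,R]$, and has slope $1$ afterwards. Then $c=R-\sqrt{R^2-r^2}\le r^2/R$. The function $w$ is $-1$ over $D_r$, is $w_r$ where $r<\rho<R$, and is nonpositive where $\rho>R$. Every direction over $D_r$ belongs to a line of $E_r$.

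Integrate the inequality of the lemma over $E_r$ using \eqref{eq:santalo}, and add to both sides the integral of $w_r^+$ over $\{p\ge r,\ r<\rho<R\}$. We get
\begin{equation}\label{eq:integrated}
\frac{n\omega_n}{2}V(r)+S_R(r)\le\int_r^Rk(t)V'(t)\,dt+\frac{2r^2}{R}\mu(E_r),
\end{equation}
where $k(t)$ is the integral of $w_r^+$ over the fiber at a point with $\rho=t$.

To compute $k$, write $r/t=\sin\alpha$ with $\alpha\in(0,\pi/2)$. The angle $a\in[0,\pi/2]$ with the radial direction has distribution $(n-1)\omega_{n-1}\sin^{n-2}a\,da$ on the fiber, so
\[
k=(n-1)\omega_{n-1}\int_0^\alpha\Big(\frac{\cos a}{\cos\alpha}-1\Big)\sin^{n-2}a\,da
=\omega_{n-1}\frac{\sin^{n+1}\alpha}{\cos\alpha}-J,
\]
where $J=n\omega_{n-1}\int_0^\alpha\sin^na\,da$. The second equality follows from the reduction formula
\[
n\int_0^\alpha\sin^na\,da=(n-1)\int_0^\alpha\sin^{n-2}a\,da-\sin^{n-1}\alpha\cos\alpha.
\]
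As a function of $t$, we have $J\ge0$, $J(r)=n\omega_n/2$ and
\[
J'(t)=-\frac{n\omega_{n-1}}{t}\,\frac{\sin^{n+1}\alpha}{\cos\alpha}.
\]
Since $V'=\omega_nt^nf'+nV/t$, it follows that
\[
kV'=\omega_{n-1}\omega_n\frac{r^{n+1}f'(t)}{\sqrt{t^2-r^2}}-(JV)'.
\]
The integral of $-(JV)'$ over $[r,R]$ is at most $\frac{n\omega_n}{2}V(r)$, which cancels the first term of \eqref{eq:integrated}. Finally, by \eqref{eq:mubound}, the last term of \eqref{eq:integrated} is at most $\omega_{n-1}\omega_nr^{n+1}(rf'(r)+nf(r))/R$.
\end{proof}

\subsection{Existence of the limit}
We first rule out that $f$ oscillates between small and arbitrarily large values.

\begin{lemma}\label{le:dichotomy}
Either $f(r)\to\infty$ as $r\to\infty$, or $f$ is bounded.
\end{lemma}

\begin{proof}
The right hand side in Proposition \ref{pr:main} is nonnegative. Integrating it over $r\in[a,R]$, for $a>0$, we get
\[
0\le\int_a^Rf'(t)\arccos\frac at\,dt+\frac1R\Big(Rf(R)-af(a)+(n-1)\int_a^Rf\Big).
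\]
After an integration by parts this gives
\[
\int_a^Rf(t)\,d\Big(\arccos\frac at\Big)\le\Big(\frac\pi2+1\Big)f(R)+\frac{n-1}{R}\int_a^Rf.
\]
If $a\le R/2$, then by \eqref{eq:slow} the interval $[a,2a]$ contributes at least $\frac\pi3\,2^{-n}f(a)$ to the left hand side. If $a>R/2$, then $f(a)\le2^nf(R)$. In both cases
\[
f(a)\le C\Big(f(R)+\frac1R\int_a^Rf\Big),
\]
with $C$ depending only on $n$. By Gr\"onwall's inequality, $f(a)\le Ce^Cf(R)$ for all $a\le R$. Hence $\sup f\le Ce^C\liminf_{R\to\infty}f(R)$.
\end{proof}

In the bounded case Proposition \ref{pr:main} says that the Abel transform of $f'$ is nonnegative, and we can invert it.

\begin{proposition}\label{pr:limit}
Assume that $f$ is bounded. Then
\[
m(r)=\frac2\pi\int_0^{\pi/2}f\Big(\frac r{\sin\alpha}\Big)\,d\alpha
\]
is nondecreasing, and its limit $\theta$ satisfies $f\le\theta$ and $\lim_{r\to\infty}f(r)=\theta$. Furthermore,
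\begin{equation}\label{eq:defect}
\int_0^\infty\frac{S(r)}{r^{n+1}}\,dr\le\frac\pi2\,\omega_{n-1}\omega_n\,(\theta-1).
\end{equation}
\end{proposition}

\begin{proof}
Since $V'\ge0$ we have $|f'|\le f'+2nf/t$, so an integration by parts shows that $\int_1^\infty|f'(t)|\,t^{-1}dt$ is finite. Letting $R\to\infty$ in Proposition \ref{pr:main}, we get
\begin{equation}\label{eq:abel}
A(r):=\int_r^\infty\frac{f'(t)\,dt}{\sqrt{t^2-r^2}}\ge\frac{S(r)}{\omega_{n-1}\omega_n\,r^{n+1}}\ge0.
\end{equation}
Fix $a\ge0$ and let $f_a(u)=f(\sqrt{a^2+u^2})$. A change of variables gives
\[
A(\sqrt{a^2+\tau^2})=\int_\tau^\infty\frac{f_a'(u)\,du}{\sqrt{u^2-\tau^2}}.
\]
By Fubini's theorem and an integration by parts,
\begin{equation}\label{eq:inversion}
\begin{aligned}
\int_0^rA(\sqrt{a^2+\tau^2})\,d\tau
&=\int_0^\infty f_a'(u)\arcsin\min\Big(1,\frac ru\Big)\,du\\
&=\int_0^{\pi/2}f_a\Big(\frac r{\sin\alpha}\Big)\,d\alpha-\frac\pi2f(a).
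\end{aligned}
\end{equation}
For $a=0$ this reads $m(r)=1+\frac2\pi\int_0^rA$. Hence $m$ is nondecreasing, and \eqref{eq:defect} follows from \eqref{eq:abel}.

For general $a$, let $r'=\sqrt{a^2+r^2}$. The number $\sqrt{a^2+r^2/\sin^2\alpha}$ lies between $r/\sin\alpha$ and $r'/\sin\alpha$. The left hand side of \eqref{eq:inversion} is nonnegative, so by \eqref{eq:slow} we have $f(a)\le(r'/r)^nm(r')$. Letting $r\to\infty$ we get $f(a)\le\theta$.

Finally, fix $\eta>1$. On $[r,\eta r]$ we have $f\le\eta^nf(\eta r)$, and everywhere $f\le\theta$. Therefore
\[
\theta-m(r)\ge\frac2\pi\arccos(1/\eta)\,\big(\theta-\eta^nf(\eta r)\big).
\]
The left hand side tends to $0$, so $\liminf f\ge\theta/\eta^n$. As $\eta>1$ is arbitrary, $f$ converges to $\theta$.
\end{proof}

\subsection{The equality case}

\begin{proof}[Proof of Theorem \ref{th:volume}]
By Lemma \ref{le:dichotomy} and Proposition \ref{pr:limit}, the limit $\theta=\theta(M)$ exists and $f\le\theta$. In particular $\theta\ge f(0)=1$. The limit does not depend on the basepoint, since $D(o',r)\subset D(o,r+d(o,o'))$. Hence the upper bound holds for balls with any center.

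Assume that $\theta=1$. By \eqref{eq:defect}, $S(r)=0$ for almost every $r$. Suppose that $p(v)\ne q(v)$ for some direction $v$. For each $r$ strictly between these two numbers, a neighborhood of $v$ lies in $\Delta_r$ and $w_r(v)\ne0$, so $S(r)>0$. This is a contradiction, and so $p=q$ everywhere.

Consider the smooth function $u=\rho^2$ along a line not passing through $o$. Then $4u-\dot u^2=4q^2=4p^2$ is constant, so $\dot u(\ddot u-2)=0$. On the open set where $\ddot u\ne2$ we have $\dot u=0$, and hence $\ddot u=0$. Thus the continuous function $\ddot u$ takes only the values $0$ and $2$. As $u$ is not constant, $\ddot u\equiv2$.

It follows that the Hessian of $\rho^2$ is twice the metric. Writing the metric in polar coordinates as $d\rho^2+g_\rho$, this says that $\partial_\rho g_\rho=2g_\rho/\rho$. Hence $g_\rho$ is $\rho^2$ times the round metric, and $\exp_o$ is an isometry.
\end{proof}

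\begin{proof}[Proof of Corollary \ref{co:asymptotic}]
The metric is complete. As $|x|\to\infty$, both $d(0,x)/|x|$ and the volume density of $g$ tend to $1$. Hence $\theta=1$, and Theorem \ref{th:volume} applies.
\end{proof}

\section{Background on straight planes}\label{se:background}

From now on $n=2$. Each line separates $M$ into two convex half-planes. The fibers $P_x$ have length $\pi$, and by \eqref{eq:crofton} the lines that meet a segment have measure twice its length.

\subsection{Crossing pairs}
For a measurable set $Z\subset P_x$, parametrized by an angle $a\in[0,\pi)$, let
\[
Q(Z)=\int_Z\int_Z|\sin(a-a')|\,da\,da'.
\]
For a measurable set of lines $Y$, denote by $Y_x\subset P_x$ the directions at $x$ of the lines in $Y$. Applying \eqref{eq:crofton} with $\Sigma$ a line, and then \eqref{eq:santalo}, we get the classical formula
\begin{equation}\label{eq:pairs}
(\mu\times\mu)\{(\ell,\ell')\in Y\times Y\text{ crossing in }\Omega\}=\int_\Omega Q(Y_x)\,dx
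\end{equation}
for every measurable $\Omega\subset M$. There is a universal constant $C$ such that
\begin{equation}\label{eq:Q}
C^{-1}|Z|^3\le Q(Z)\le C\int_Z\sin^2a\,da.
\end{equation}
Indeed, for $k=1,2$ and any $a'$, the integral $\int_Z|\sin(a-a')|^k\,da$ is at least a constant times $|Z|^{k+1}$. The case $k=1$ gives the lower bound. The case $k=2$ gives the upper one, since
\[
Q(Z)\le2|Z|\int_Z\sin a\,da\le2|Z|^{3/2}\Big(\int_Z\sin^2a\,da\Big)^{1/2}.
\]

\subsection{The gap as a measure of parallels}

\begin{lemma}\label{le:separating}
Let $\ell$ be a line and $x\notin\ell$. Then $\beta_\ell(x)$ is the measure of the set of lines that separate $x$ from $\ell$. In particular, $\beta_\ell$ vanishes identically if and only if almost every line meets $\ell$.
\end{lemma}

\begin{proof}
Let $\gamma$ parametrize $\ell$. Almost every line meets either none or exactly two of the sides of the triangle with vertices $x$, $\gamma(-T)$ and $\gamma(T)$. Hence the lines that separate $x$ from the segment $\gamma([-T,T])$ have measure
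\[
d(x,\gamma(T))+d(x,\gamma(-T))-2T.
\]
As $T\to\infty$ these sets decrease to the set of lines separating $x$ from $\ell$, so the first claim follows from \eqref{eq:gap}. For the second, note that every line disjoint from $\ell$ separates $\ell$ from some point of a fixed countable dense set.
\end{proof}

\section{Planes with a line that meets almost every line}\label{se:oneline}

The lines through $o$ form a null set, and we discard them. Orient $M$, and direct every other line so that $o$ lies on its left. At each of its points, the line then makes an angle $a\in(0,\pi)$ with $\nabla\rho$, measured counterclockwise. We use $a$ as the coordinate on $P_x$, so that $\dot\rho=\cos a$ and $q=\rho\sin a$.

We say that $\ell'$ \emph{overtakes} $\ell$ if they cross at a point where $a'>a$. Equivalently, $\ell'$ passes from the right of $\ell$ to its left. Of two crossing lines, exactly one overtakes the other. Let $g_r(\ell)$ be the measure of the lines in $E_r$ that overtake $\ell$. By \eqref{eq:crofton} and \eqref{eq:pairs},
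\begin{gather}
g_r(\ell)=\int_\ell\Gamma_r\,ds,\qquad
\Gamma_r(x,a)=\int_a^\pi\mathbf 1_{\{p(x,a')<r\}}\sin(a'-a)\,da',\label{eq:g}\\
\int_{E_r}g_r\,d\mu=\frac12\int_MQ\big((E_r)_x\big)\,dx.\label{eq:gtotal}
\end{gather}

In the Euclidean plane $\mu(E_r)=2\pi r$ and $g_r=\pi r$. Our plan is to show that, when $\theta$ is finite, $g_r$ is close to $\pi r$ at suitable large scales, whereas $\mu(E_r)$ is at least about $2\pi\theta r$. The next lemma then shows that two rays cannot catch all of $E_r$ unless $\theta=1$.

\subsection{Lines that meet a ray}

\begin{lemma}\label{le:order}
Let $Y$ be the set of lines in $E_r$ that meet a given ray from $o$. Then, for every $t\ge0$,
\[
\frac12\big((\mu(Y)-t)^+\big)^2\le\int_Y(g_r+\beta-t)^+\,d\mu.
\]
\end{lemma}

\begin{proof}
After crossing the ray, all lines of $Y$ enter the same open half-plane $H$, whose boundary is the line containing the ray. For distinct $\ell,\ell'\in Y$, write $\ell\prec\ell'$ if $\ell'$ overtakes $\ell$ or separates it from $o$. If the two lines are disjoint, the one that meets the ray first separates the other from $o$. Hence exactly one of $\ell\prec\ell'$ and $\ell'\prec\ell$ holds.

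Let $W(\ell)$ be the part of $H$ lying strictly on the right of $\ell$. If $\ell\prec\ell'$, then $\ell'$ is eventually on the left of $\ell$, and $\ell$ is eventually on the right of $\ell'$. So $W(\ell')\setminus W(\ell)$ contains a ray of $\ell$. On the other hand, $W(\ell)\setminus W(\ell')$ is empty if the lines do not cross in $H$, and lies in the triangle they form with $\partial H$ if they do. Therefore $\ell\prec\ell'$ if and only if $W(\ell)\setminus W(\ell')$ is bounded. This shows that $\prec$ is transitive, so it is a total order.

Let $u(\ell)=\mu\{\ell'\in Y:\ell\prec\ell'\}$. Among $k+1$ distinct lines exactly one is the smallest, so by symmetry
\[
\int_Yu^k\,d\mu=\frac{\mu(Y)^{k+1}}{k+1}\qquad\text{for every }k\ge0.
\]
Hence the distribution of $u$ is the Lebesgue measure on $[0,\mu(Y)]$, and the left hand side of the lemma equals $\int_Y(u-t)^+d\mu$. Finally, $u\le g_r+\beta$ by Lemma \ref{le:separating}.
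\end{proof}

\begin{lemma}\label{le:finite}
If almost every line meets some line $\ell_0$, then $\theta(M)$ is finite.
\end{lemma}

\begin{proof}
Take $o\in\ell_0$. Applying Lemma \ref{le:order} with $t=0$ to the two rays of $\ell_0$, we get
\[
\tfrac14\,\mu(E_r)^2\le\int_{E_r}(g_r+\beta)\,d\mu.
\]
Next, integrate over $E_r$ the inequality of Lemma \ref{le:line} for $F(t)=(t-r)^+$. Here $w^+=0$ and $c=r$, so
\begin{equation}\label{eq:crude}
\pi V(r)+\int_{\{p<r<\rho\}}(1-|\cos a|)\,d\lambda+\int_{E_r}\beta\,d\mu\le2r\mu(E_r).
\end{equation}
Since $\sin^2a\le2(1-|\cos a|)$, it follows from \eqref{eq:gtotal} and \eqref{eq:Q} that $\int_{E_r}(g_r+\beta)\,d\mu$ is at most a constant times the left hand side of \eqref{eq:crude}. Therefore $\mu(E_r)\le Cr$ for some constant $C$, and then \eqref{eq:crude} gives $V(r)\le2Cr^2/\pi$.
\end{proof}

\subsection{Lines at large scales}
In this subsection we assume only that $\theta=\theta(M)$ is finite. By \eqref{eq:defect} there are radii $r_j\to\infty$ with $S(r_j)/r_j^2\to0$. Let $M_j$ be the plane $M$ with its distances divided by $r_j$. All quantities below are computed in $M_j$, we write $E$, $g$ and $\Gamma$ for $E_1$, $g_1$ and $\Gamma_1$, and limits are taken as $j\to\infty$. By Proposition \ref{pr:limit}, for every $t>0$ we have
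\begin{equation}\label{eq:rescaled}
\pi\theta t^2\ge V(t)\to\pi\theta t^2,\qquad S(1)\to0,\qquad\int_t^\infty\frac{S(r)}{r^3}\,dr\to0.
\end{equation}
In particular, on each set $\{\rho\le N\}$ the joint distribution of $(\rho,a)$ under $\lambda$ converges weakly to $\theta$ times the Euclidean one. Also, $\mu(E)$ stays bounded, since every line of $E$ has length at least $2$ inside $D_2$.

\begin{lemma}\label{le:measure}
For all $N>1$ and $\eta>0$ we have
\[
\lambda\{\rho\le N,\ |p-q|>\eta\}\to0\qquad\text{and}\qquad\lambda(\Delta_1\cap\{\rho\le N\})\to0.
\]
\end{lemma}

\begin{proof}
Let $v$ belong to the first set, and let $r$ lie in the middle half of the interval between $p(v)$ and $q(v)$. Then $\eta/4\le r\le N$ and $v\in\Delta_r$. By \eqref{eq:w},
\[
|(1+w_r(v))^2-1|=\frac{|r^2-q^2|}{\rho^2-r^2}\ge\Big(\frac{\eta}{4N}\Big)^2,
\]
so $|w_r(v)|$ is bounded below in terms of $\eta$ and $N$. By Tonelli's theorem, the measure of the first set is at most a constant, depending only on $\eta$ and $N$, times $\int_{\eta/4}^\infty S(r)r^{-3}dr$. This tends to $0$ by \eqref{eq:rescaled}.

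A direction in $\Delta_1$ satisfies either $|p-q|>\eta$ or $|q-1|\le\eta$. The upper limit of $\lambda\{\rho\le N,\ |q-1|\le\eta\}$ is at most $\theta$ times its Euclidean value, which tends to $0$ with $\eta$. This proves the second claim.
\end{proof}

\begin{proposition}\label{pr:large}
We have $\liminf\mu(E)\ge2\pi\theta$ and $\int_E(g+\beta-\pi)^+\,d\mu\to0$.
\end{proposition}

\begin{proof}
A line has length at most $2N$ inside $D_N$. By \eqref{eq:santalo} and Lemma \ref{le:measure},
\[
2N\mu(E)\ge\lambda\{p<1,\ \rho<N\}=\lambda\{q<1,\ \rho<N\}+o(1).
\]
The right hand side converges to $\theta$ times its Euclidean value, and that value is at least $4\pi\sqrt{N^2-1}$. Letting $N\to\infty$ we get the first claim.

Our next step is to show that
\begin{equation}\label{eq:upper}
\limsup\int_Eg\,d\mu\le2\pi^2\theta.
\end{equation}
We split the integral in \eqref{eq:gtotal} at $\rho=N$, with $N\ge2$. By Lemma \ref{le:measure}, over $D_N$ we can replace the condition $p<1$ by $q<1$ with an error $o(1)$. The integrand is then a continuous function of $\rho$, so this part converges to $\theta$ times its Euclidean value. That value is at most $\frac12(2\pi)^2$.

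Outside of $D_N$ we use the bound $Q(E_x)\le C\int_{E_x}\sin^2a\,da$. The directions with $q<2$ contribute at most a constant times $\rho^{-3}$. The directions of $E_x$ with $q\ge2$ lie in $\Delta_1$, and by \eqref{eq:w} they satisfy
\[
|w_1|\ge\frac{q^2-1}{2(\rho^2-1)}\ge\frac38\sin^2a.
\]
Hence the part outside of $D_N$ is at most a constant times $\theta/N+S(1)$. Letting $j\to\infty$ and then $N\to\infty$ we get \eqref{eq:upper}.

We now show that
\begin{equation}\label{eq:lower}
\int_E(\pi-g)^+\,d\mu\to0.
\end{equation}
The Euclidean version of $\Gamma$ is the continuous function
\[
G(\rho,a)=\int_a^\pi\mathbf 1_{\{\rho\sin a'<1\}}\sin(a'-a)\,da'.
\]
For $0\le p<\rho$, let $a_0=\arcsin(p/\rho)$ and define
\[
h_+(\rho,p)=\frac{G(\rho,a_0)}{\cos a_0},\qquad h_-(\rho,p)=\frac{G(\rho,\pi-a_0)}{\cos a_0}.
\]
In the Euclidean plane $g=\pi$, so \eqref{eq:g} gives $\int_p^\infty(h_++h_-)\,d\rho=\pi$ for $0<p<1$. Along a Euclidean line with $p<1$ we have $G\le2$ and $G=O(\rho^{-2})$, uniformly in $p$. Hence, given $\delta>0$, there are $\varepsilon>0$ and $N>1+\varepsilon$ such that
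\[
\int_{p+\varepsilon}^N(h_++h_-)\,d\rho\ge\pi-\delta\qquad\text{for all }0<p<1.
\]

On the set $K=\{p<1,\ p+\varepsilon\le\rho\le N\}\subset PM_j$ consider the function
\[
h=h_+(\rho,p)\,(\cos a)^++h_-(\rho,p)\,(\cos a)^-.
\]
Along a line $\ell\in E$, the function $\rho$ runs through $[p+\varepsilon,N]$ at least once downwards and at least once upwards. As $\dot\rho=\cos a$ and $h_\pm\ge0$, we have $\int_{\ell\cap K}h\,ds\ge\pi-\delta$. By \eqref{eq:g} and \eqref{eq:santalo},
\[
\int_E(\pi-g)^+\,d\mu\le\delta\mu(E)+\int_K|\Gamma-G|\,d\lambda+\int_K|G-h|\,d\lambda.
\]
The first integral on the right is at most $\pi\lambda(\Delta_1\cap\{\rho\le N\})$. In the second one, $G-h$ is a fixed continuous function of $(\rho,a,p)$ on a compact set, and it vanishes when $\rho\sin a=p$, that is, when $q=p$. By Lemma \ref{le:measure} both integrals tend to $0$. As $\delta$ is arbitrary and $\mu(E)$ is bounded, we get \eqref{eq:lower}.

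Finally, we have
\[
\int_E(g-\pi)^+d\mu=\int_Eg\,d\mu-\pi\mu(E)+\int_E(\pi-g)^+d\mu.
\]
This tends to $0$ by the first claim, \eqref{eq:upper} and \eqref{eq:lower}. Since $\int_E\beta\,d\mu\le S(1)\to0$, the second claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:oneline}]
The Euclidean plane satisfies all five statements, and (3) is equivalent to (4) by Lemma \ref{le:separating}.

$(3)\Rightarrow(1)$: Take $o$ on a line $\ell_0$ that is met by almost every line. By Lemma \ref{le:finite}, $\theta$ is finite, so we can consider the planes $M_j$. Up to a null set, $E$ is the union of the sets $Y_1$ and $Y_2$ of lines of $E$ that meet each of the two rays of $\ell_0$. Lemma \ref{le:order} with $t=\pi$ and Proposition \ref{pr:large} give $\limsup\mu(Y_i)\le\pi$ for $i=1,2$. Therefore
\[
2\pi\theta\le\liminf\mu(E)\le2\pi.
\]
By Theorem \ref{th:volume}, $M$ is flat.

$(2)\Rightarrow(3)$: Let $\ell_0$ satisfy the parallel postulate. The directions of the lines disjoint from $\ell_0$ meet each fiber $P_x$ in at most one point. They form a $\lambda$-null set, so by \eqref{eq:santalo} these lines form a $\mu$-null set.

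$(5)\Rightarrow(4)$: For each $x$, the function $\gamma\mapsto B_\gamma(x)$ on the circle of geodesics starting at $o$ is an infimum of continuous functions. It is then upper semicontinuous, and so continuous at a residual set of points. Busemann functions are $1$-Lipschitz, so letting $x$ range over a countable dense set we find a geodesic at which the map $\gamma\mapsto B_\gamma$ is continuous. Call this geodesic $\bar\gamma$. By hypothesis $-B_\gamma$ is a horofunction, and $\bar\gamma$ is optimal for it. By Proposition \ref{pr:azemar} we have $-B_\gamma=B_{\bar\gamma}$.
\end{proof}

\section{The problems of Burns and Knieper}\label{se:BK}

\subsection{The parallel postulate}
Question \ref{qu:parallel} does not assume the absence of conjugate points, so in this subsection we do not assume it either. It follows from the postulate by a standard index argument, which we include for completeness.

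\begin{lemma}\label{le:straight}
A Riemannian plane in which every geodesic satisfies the parallel postulate has no conjugate points.
\end{lemma}

\begin{proof}
Fix a geodesic $\gamma$, and let $\mathcal F$ consist of $\gamma$ and all the geodesics disjoint from it. By the postulate, the members of $\mathcal F$ cover the plane and are pairwise disjoint.

Suppose that a member crosses itself transversally at a point $x$. As its image has measure zero, there are other members through points converging to $x$, and we can assume that their directions at these points converge. The limit direction is transverse to one of the two branches at $x$, so these members eventually meet that branch, which is a contradiction. Hence no two members cross transversally, whether they are distinct or not. It follows that their directions form a continuous line field, which is spanned by a continuous unit vector field $e$.

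By the theorem of turning tangents, along a piecewise smooth simple closed curve without cusps the angle from $e$ to the tangent changes by $\pm2\pi$, where the jumps at corners are taken in $(-\pi,\pi)$. In particular $\gamma$ is not closed. As $\gamma$ was arbitrary, every geodesic is injective.

Suppose that another geodesic $\sigma$ meets $\gamma$ twice. Then $\sigma\notin\mathcal F$, so $\sigma$ is nowhere tangent to $e$, and there is a simple closed curve made of an arc of $\gamma$ and an arc of $\sigma$. Traverse it so that the angle with $e$ is $0$ along $\gamma$. After the first corner the angle lies in $(-\pi,\pi)$, and it stays in this interval along $\sigma$. After the second corner it lies in $(-2\pi,2\pi)$, which is a contradiction.

Hence any two points are joined by only one geodesic segment. That segment must be minimizing, so there are no conjugate points.
\end{proof}

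\begin{proof}[Proof of Corollary \ref{co:parallel}]
Combine Lemma \ref{le:straight} with Theorem \ref{th:oneline}.
\end{proof}

\subsection{Foliations by lines at bounded distance}
We return to a plane without conjugate points. The \emph{strip} between two disjoint lines is the intersection of the two closed half-planes that they bound and that contain both lines.

\begin{lemma}\label{le:strip}
Let $\ell_0$ and $\ell_1$ be disjoint lines at finite Hausdorff distance. Then the lines that have a ray in the strip between them form a null set.
\end{lemma}

\begin{proof}
As both lines are isometrically embedded, they have unit speed parametrizations such that $d(\gamma_0(t),\gamma_1(t))\le b$ for some constant $b$ and all $t$. Let $T=2b+1$, and for $k\in\mathbb Z$ let $\sigma_k$ be the segment from $\gamma_0(kT)$ to $\gamma_1(kT)$. These segments are at distance at least $1$ from each other. They cut the strip into convex quadrilaterals $\Omega_k$, where $\Omega_k$ lies between $\sigma_k$ and $\sigma_{k+1}$ and has perimeter at most $2T+2b$.

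By \eqref{eq:crofton}, the lines that meet $\Omega_k$ have measure at most its perimeter. Applying \eqref{eq:pairs} to these lines we get $2\pi\area(\Omega_k)\le(2T+2b)^2$. So the areas are bounded by some constant $A_0$.

A ray in the strip meets $\sigma_k$ either for all large $k$ or for all large $-k$. By symmetry it suffices to show that, for each $k_0$, the set $Y$ of lines that meet $\sigma_k$ for all $k\ge k_0$ is null. We have $\mu(Y)\le2b$. For $k\ge k_0$, each line of $Y$ has length at least $1$ in $\Omega_k$, so $\int_{\Omega_k}|Y_x|\,dx\ge\mu(Y)$ by \eqref{eq:santalo}. By \eqref{eq:Q} and H\"older's inequality,
\[
\int_{\Omega_k}Q(Y_x)\,dx\ge\frac{\mu(Y)^3}{CA_0^2}.
\]
Two lines cross at most once, so by \eqref{eq:pairs} the sum of these integrals over all $k\ge k_0$ is at most $\mu(Y)^2$. Hence $\mu(Y)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:foliation}]
Fix a leaf $\ell_0$ and a countable dense set of points. The leaves give one direction at each point, so they form a null set of lines.

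Let $\ell$ be a line disjoint from $\ell_0$ that is not a leaf, and take $x\in\ell$. The leaf through $x$ crosses $\ell$ transversally. As leaves do not cross each other, the leaves through points converging to $x$ converge to the leaf through $x$. Hence $\ell$ crosses a leaf $\ell_1$ that passes through a point of our countable set. One of the two rays into which $\ell_1$ divides $\ell$ then lies in the strip between $\ell_0$ and $\ell_1$.

There are only countably many such strips, so by Lemma \ref{le:strip} almost every line meets $\ell_0$. By Theorem \ref{th:oneline} the plane is flat.
\end{proof}

\end{document}
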